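\documentclass[onecolumn,a4paper]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{co}{Corollary}
\newtheorem{lm}{Lemma}
\newtheorem{pr}{Property}
\newtheorem{pro}{Proposition}
\newcommand{\vc}[1]{\boldsymbol{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Ex}{\mathrm{E}}
\newcommand{\dH}{d_{\rm H}}
\newcommand{\eop}{\hfill$\blacksquare$}

\begin{document}

\title{Uncomputability of the Strong Converse Exponent\\ for Degraded Broadcast Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The capacity region of a discrete memoryless degraded broadcast channel has a single-letter formula, and outside this region the probability of correct decoding decays exponentially. We prove that the optimal exponent of this decay is uncomputable. No algorithm approximates it to within any fixed additive constant, and no algorithmic family of converse bounds comes that close to it. In particular, it has no computable single-letter formula. The key step is an embedding theorem: the capacity region of an arbitrary two-receiver broadcast channel can be recovered from the exponents of physically degraded channels.
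\end{abstract}

\section{The Strong Converse Exponent of the Degraded Broadcast Channels}

Fix finite alphabets $\mc X,\mc Y,\mc Z$. A physically degraded broadcast channel (DBC) is a memoryless channel on which the input $x$ produces the outputs $(y,z)$ with probability
\[
W_1(y|x)W_2(z|y).
\]
Receiver 1 observes $y$ and receiver 2 observes $z$. We write $W=(W_1,W_2)$. Logarithms are natural and $[N]=\{1,\dots,N\}$. Boldface letters are sequences of length $n$, and maps act on them letter by letter.

A code of length $n$ consists of message sets $\mc K,\mc L$, a possibly stochastic encoder from $\mc K\times\mc L$ to $\mc X^n$, and decoders $\psi_1:\mc Y^n\to\mc K$ and $\psi_2:\mc Z^n\to\mc L$. With independent uniform messages $K$ and $L$, its probability of correct decoding is
\[
{\rm P}_{\rm c}=\Pr\{\psi_1(\vc Y)=K,\ \psi_2(\vc Z)=L\}.
\]
The capacity region $\mc C(W)$ is the closure of the set of rate pairs attainable with ${\rm P}_{\rm c}\to1$. The problem goes back to Cover \cite{cov}, and its solution is classical.

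\begin{Th}[Bergmans \cite{ber}, Gallager \cite{gal}, Ahlswede and K\"orner \cite{ak}]
The region $\mc C(W)$ consists of the nonnegative pairs $(R_1,R_2)$ such that $R_1\le I(X;Y|U)$ and $R_2\le I(U;Z)$ for some $U\leftrightarrow X\leftrightarrow Y\leftrightarrow Z$ with $|\mc U|\le|\mc X|+1$.
\end{Th}

Ahlswede, G\'acs and K\"orner \cite{agk} proved the strong converse, and Liu, van Handel and Verd\'u \cite{lhv} gave a second-order refinement. Oohama \cite{ooh} studied how fast ${\rm P}_{\rm c}$ must vanish outside $\mc C(W)$. Following him, set
\[
G^{(n)}(R_1,R_2|W)=\min\Big(-\frac1n\log{\rm P}_{\rm c}\Big),\qquad
G(R_1,R_2|W)=\lim_{n\to\infty}G^{(n)}(R_1,R_2|W),
\]
where the minimum is over the codes of length $n$ with $\log|\mc K|\ge nR_1$ and $\log|\mc L|\ge nR_2$.

\begin{Th}[Oohama \cite{ooh}]
There is an explicit single-letter function $F\le G$ such that $F(R_1,R_2|W)>0$ whenever $(R_1,R_2)\notin\mc C(W)$.
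\end{Th}

This leaves the problem of determining $G$. For a single receiver the answer is the single-letter formula of Arimoto \cite{ari} and Dueck and K\"orner \cite{dk}. Single-letter formulas have since been found for the Wyner--Ahlswede--K\"orner problem by Takeuchi and Watanabe \cite{tw}, and for the Wyner--Ziv problem by Watanabe \cite{wat}. One would expect the same for the DBC. We show that no such formula exists.

\section{Main Result}

For $\lambda_1,\lambda_2\in(0,\frac12]$ define
\[
\Omega(\lambda_1,\lambda_2|W)=\sup\frac1n\log\big(|\mc K|^{\lambda_1}|\mc L|^{\lambda_2}{\rm P}_{\rm c}\big),
\]
where the supremum is over all codes of all lengths.

\begin{pr}\label{pr:basic}\mbox{}
\begin{itemize}
\item[a)] $G=\inf_nG^{(n)}$, and $G$ is nondecreasing in each rate. The $k$-fold product channel satisfies $G(kR_1,kR_2|W^k)=kG(R_1,R_2|W)$.
\item[b)] $\Omega(\lambda_1,\lambda_2|W)=\sup_{R_1,R_2\ge0}\{\lambda_1R_1+\lambda_2R_2-G(R_1,R_2|W)\}$. The supremum may be restricted to $R_1+R_2\le2\log(|\mc Y||\mc Z|)$.
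\end{itemize}
\end{pr}

Appendix \ref{ap:basic} contains the proof.

Now let $T(y,z|x)$ be an \emph{arbitrary} discrete memoryless broadcast channel. For $\mu\ge1$, let $C_\mu(T)$ be the maximum of $R_1+\mu R_2$ over its private-message capacity region. The values $C_\mu$ with $\mu>1$, taken for both orderings of the receivers, determine that region.

For integers $J,N\ge2$ we define a DBC $W_{T,J,N}$. Put $\mc S=\mc Z\times[N]$. The input is $\bar X=(X,M)\in\mc X\times[N]$.
\begin{itemize}
\item The first channel draws $(Y,Z)$ from $T(\cdot,\cdot|X)$. It also draws a uniform position $U\in[J]$ and a uniform vector of decoys $V\in\mc S^{J-1}$, independently of each other and of the rest. It inserts $S=(Z,M)$ into $V$ at position $U$ to form a list $\Lambda\in\mc S^J$, and outputs $\bar Y=(Y,\Lambda)$.
\item The second channel draws a fresh uniform $U'\in[J]$. Its output $\bar Z$ is the entry of $\Lambda$ at position $U'$.
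\end{itemize}

\begin{Th}\label{th:embed}
Let $T$ be any broadcast channel and let $\mu>1$. For $0<\lambda\le1/(2\mu)$ set
\[
\hat C(\lambda,J,N)=\frac{\Omega(\lambda,\mu\lambda|W_{T,J,N})-\mu\lambda\log N+\log J}{\lambda}.
\]
Then $\hat C(\lambda,J,N)\ge C_\mu(T)$ for all $\lambda,J,N$, and
\[
\lim_{\lambda\to0}\ \limsup_{J\to\infty}\ \limsup_{N\to\infty}\ \hat C(\lambda,J,N)=C_\mu(T).
\]
\end{Th}

Finding $G$ for degraded channels is therefore at least as hard as finding the capacity region of every broadcast channel. For the latter problem even Marton's inner bound \cite{mar79} is not tight, as Huang, Liu and Liu \cite{hll} recently showed. We use Theorem \ref{th:embed} to prove our main result.

\begin{Th}\label{th:main}
Fix any constant $\Delta_0\ge0$. There is no algorithm that, given a DBC $W$ with rational transition probabilities and rational rates $R_1,R_2$, prints a finite or infinite sequence of rational numbers whose supremum lies in
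\[
\big[\,G(R_1,R_2|W)-\Delta_0,\ G(R_1,R_2|W)\,\big].
\]
\end{Th}

\begin{co}\label{co:main}
Fix any rational $\Delta_0>0$.
\begin{itemize}
\item[a)] No algorithm computes $G$ to within $\Delta_0$ for all rational DBCs and rates. In particular, $G$ is not given by any single-letter or finite-letter expression that can be evaluated by an algorithm.
\item[b)] Consider any sound, recursively axiomatized theory that can express the inequalities $G(R_1,R_2|W)>c$ with rational data. There are rational $W,R_1,R_2,c$ with $G(R_1,R_2|W)>c+\Delta_0$ for which the theory does not prove $G(R_1,R_2|W)>c$.
\end{itemize}
\end{co}

For a), subtract $\Delta_0$ from the output of such an algorithm. For b), print every $c$ for which a proof exists. In both cases Theorem \ref{th:main} applies.

The reason for these results is that degradedness does not survive conditioning on correct decoding. On $W_{T,J,N}$ with large $N$, a good code bets that receiver 2 draws the true entry at nearly every time. This costs $\log J$ in the exponent and gains $\log N$ in rate. When the bet is won, receiver 2 knows $Z$, while receiver 1 cannot tell $Z$ from the decoys. What remains is a coding problem for $T$.

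We condition on correct decoding as in Gu and Effros \cite{ge} and Tyagi and Watanabe \cite{tyw}. The source of undecidability is the theorem on subgroup tests of Bowen, Chapman, Lubotzky and Vidick \cite{bclv,bcv}, which builds on \cite{mip}. One step uses an idea from the counterexample of Feige and Verbitsky \cite{fv} on parallel repetition: if answers repeat the questions of other rounds, one lucky event can serve several rounds. Earlier undecidability results in information theory include those for channels with memory \cite{ep} and for exact solvability of network coding problems \cite{li}. Here the channel is memoryless, has two receivers, and has a single-letter capacity region.

\section{Proof of the Results}

For a random variable $V$ with a specified finite range $\mc V$, define its \emph{deficiency} given $E$ by
\[
\Delta(V|E)=\log|\mc V|-H(V|E)\ge0.
\]
We use without comment the identities
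\[
\Delta(V,V'|E)=\Delta(V|E)+\Delta(V'|V,E),\qquad
\Delta(V|E,E')=\Delta(V|E)+I(V;E'|E).
\]
Let $\dH$ be the Hamming distance divided by $n$, and let $h$ be the binary entropy function. We need three standard facts.
\begin{itemize}
\item[(F1)] Marton's inner bound \cite{mar79}, applied to $T^n$. Let $(K,L,\vc X)$ have any joint law, and let $(\vc Y,\vc Z)$ be the output of $T^n$ on input $\vc X$. Then $I(K;\vc Y)+\mu I(L;\vc Z)-I(K;L)\le nC_\mu(T)$ for $\mu\ge1$.
\item[(F2)] Marton's coupling inequality \cite{mar86}. Any law $Q$ can be coupled with a product law $P$ so that $\Ex\,\dH\le\sqrt{D(Q\|P)/(2n)}$.
\item[(F3)] Fano's inequality. If $\vc V,\vc V'\in\mc V^n$ and $d=\Ex\,\dH(\vc V,\vc V')$, then $H(\vc V|\vc V')\le n[h(d)+d\log|\mc V|]$.
\end{itemize}

The first lemma says that decoys hide a symbol as long as its position is uncertain. Its proof is in Appendix \ref{ap:hide}.

\begin{lm}\label{lm:hide}
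Let $E$ and $(U_t,Z_t,V_t)\in[J]\times\mc Z\times\mc Z^{J-1}$, $t\in[n]$, have any joint law. Let $\Lambda_t\in\mc Z^J$ be obtained by inserting $Z_t$ into $V_t$ at position $U_t$. Then
\[
\Delta(\vc\Lambda|E)\le2\Delta(\vc V|E,\vc U,\vc Z)+|\mc Z|\,\frac{\Delta(\vc U|E,\vc\Lambda)+n\log2}{\log J}.
\]
\end{lm}

{\it Proof of Theorem \ref{th:embed}:}
For the lower bound, take a reliable code for $T$ and append $\vc M\in[N]^n$ to the message of receiver 2. Receiver 1 ignores the lists, and receiver 2 treats $\bar{\vc Z}$ as $\vc S$. The event $\vc U'=\vc U$ has probability $J^{-n}$ and is independent of the messages and of $(\vc Y,\vc Z)$. Hence ${\rm P}_{\rm c}\ge(1-o(1))J^{-n}$, which gives $\hat C\ge C_\mu(T)$.

For the upper bound assume $\lambda\le1/(6+2\mu)$. Constants in $O(\cdot)$ depend only on $T$ and $\mu$. Take a code for $W_{T,J,N}$ and put $\omega=\log(|\mc K|^\lambda|\mc L|^{\mu\lambda}{\rm P}_{\rm c})$. Since $C_\mu(T)\ge0$, we may assume that
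\begin{equation}\label{eq:good}
\omega\ge n(\mu\lambda\log N-\log J).
\end{equation}

\emph{Step 1: change of measure.}
Let $P$ be the joint law of $(K,L,\bar{\vc X},\vc Y,\vc Z,\vc U,\vc V,\vc U')$, and let $Q$ be $P$ conditioned on correct decoding. All information quantities below refer to $Q$. Under $Q$, the message $K$ is a function of $(\vc Y,\vc\Lambda)$ and $L$ is a function of $\bar{\vc Z}$. Set
\[
D_1=D\big(Q_{\vc Y\vc Z|KL\bar{\vc X}}\,\big\|\,T^n\,\big|\,Q_{KL\bar{\vc X}}\big)
+\Delta(\vc U,\vc V|K,L,\bar{\vc X},\vc Y,\vc Z).
\]
Let $\Theta_t=U'_t-U_t\bmod J$ and $\sigma=H(\vc\Theta)/n$. Let $f$ be the expected fraction of times with $\Theta_t\ne0$. Then $\sigma\le\log J$ and $\sigma\le h(f)+f\log J$. The chain rule for divergence gives
\[
-\log{\rm P}_{\rm c}=D(Q\|P)\ge\Delta(K,L)+D_1+n(\log J-\sigma).
\]
Since $\log|\mc K|\ge H(K)$ and $\log|\mc L|\ge H(L)$, it follows that
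\begin{equation}\label{eq:om}
\omega\le\lambda H(K)+\mu\lambda H(L)-I(K;L)-D_1-n\log J+n\sigma.
\end{equation}

\emph{Step 2: the positions remain uncertain.}
We have $I(K,L;\vc U,\vc V)\le D_1$. Given $(\vc U,\vc V)$, the pair $(K,L)$ is determined by $(\vc Y,\vc S,\vc\Theta)$. Also, given $(\vc U,\vc V)$, the message $L$ is determined by $\vc\Theta$ and the letters $S_t$ with $\Theta_t=0$. Therefore
\begin{align*}
H(K,L)&\le n\log|\mc Y|+n\log|\mc S|+D_1+n\sigma,\\
\ell:=n\log|\mc S|+D_1+n\sigma-H(L)&\ge fn\log|\mc S|.
\end{align*}
Substitute $H(K)=H(K,L)-H(L)+I(K;L)$ in (\ref{eq:om}) and use (\ref{eq:good}). This yields
\begin{equation}\label{eq:apriori}
(\mu-1)\lambda\ell+\tfrac12I(K;L)+\tfrac12D_1\le n\big[\lambda\log|\mc Y|+\mu\lambda\log|\mc Z|+2\sigma\big].
\end{equation}
Because $\sigma\le\log J$, this forces $f\to0$ as $N\to\infty$, uniformly over the codes. Take $N$ so large, in terms of $\lambda$ and $J$, that $\sigma\le\lambda^2$. Then (\ref{eq:apriori}) gives
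\begin{equation}\label{eq:small}
\ell=O(n),\qquad I(K;L)+D_1=O(\lambda n).
\end{equation}
Next, $H(L|K)\le D_1+H(\vc S|K)+n\sigma$, which means $\Delta(\vc S|K)\le\ell+I(K;L)$. The map $(S,U,V)\mapsto(U,\Lambda)$ is a bijection. Hence
\begin{equation}\label{eq:pos}
\Delta(\vc U|K,\vc Y,\vc\Lambda)\le n\log|\mc Y|+\Delta(\vc U,\vc\Lambda|K)
\le n\log|\mc Y|+\Delta(\vc S|K)+D_1=O(n).
\end{equation}

\emph{Step 3: removing the lists.}
Split the lists and the decoys into their $\mc Z$-parts and $[N]$-parts, writing $\vc\Lambda=(\vc\Lambda^Z,\vc\Lambda^M)$ and $\vc V=(\vc V^Z,\vc V^M)$. Put $E=(K,\vc Y,\vc\Lambda^M)$. Since $\vc\Lambda^M$ is a function of $(\vc M,\vc U,\vc V^M)$, we have
\[
\Delta(\vc V^Z|E,\vc U,\vc Z)\le D_1,\qquad I(K;\vc Y,\vc\Lambda^M)\le I(K;\vc Y,\vc M)+D_1.
\]
Lemma \ref{lm:hide} and (\ref{eq:pos}) now give
\[
H(K)\le I(K;\vc Y,\vc\Lambda^M)+\Delta(\vc\Lambda^Z|E)\le I(K;\vc Y,\vc M)+3D_1+O(n/\log J).
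\]
We also have $H(L)\le I(L;\vc Z,\vc M)+D_1+n\sigma$. Insert both bounds in (\ref{eq:om}). The coefficient $(3+\mu)\lambda-1$ of $D_1$ is negative, so
\begin{equation}\label{eq:om2}
\frac{\omega+n\log J}{\lambda}\le I(K;\vc Y,\vc M)+\mu I(L;\vc Z,\vc M)-I(K;L)+O\Big(\lambda+\frac1{\log J}\Big)n.
\end{equation}

\emph{Step 4: returning to $T$.}
The first three terms on the right of (\ref{eq:om2}) sum to
\[
\big[I(K;\vc Y|\vc M)+\mu I(L;\vc Z|\vc M)-I(K;L|\vc M)\big]+\big[I(K;\vc M|L)+\mu I(L;\vc M)\big].
\]
The second bracket is at most $\mu n\log N$. To bound the first, apply (F2) conditionally on $(K,L,\bar{\vc X})$. By (\ref{eq:small}), the pair $(\vc Y,\vc Z)$ can be coupled with a true output of $T^n$ on input $\vc X$, at expected distance $O(\sqrt\lambda)$. By (F3), passing to the true output changes the first bracket by $O(\sqrt\lambda\log\frac1\lambda)n$. After this change the bracket is at most $nC_\mu(T)$, by (F1) applied for each value of $\vc M$. Thus, for all large $N$,
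\[
\hat C(\lambda,J,N)\le C_\mu(T)+O\Big(\sqrt\lambda\log\frac1\lambda+\frac1{\log J}\Big).
\]
This proves the theorem. \eop

To prove Theorem \ref{th:main} we need hard channels $T$ for Theorem \ref{th:embed}. We obtain them from subgroup tests in three steps.

A \emph{test} $\mc T=(\Sigma,\mc W,\mc P)$ consists of a finite set $\Sigma$, a ball $\mc W$ of radius at least one about the identity $1$ in the free group on $\Sigma$, and a family $\mc P$ of subsets of $\mc W$ containing $1$. Let the free group act on the right on a nonempty finite set. A point $t$ \emph{passes} if $\{w\in\mc W:tw=t\}\in\mc P$. The test is \emph{perfect} if all points pass in some finite action. Its \emph{value} is the supremum, over finite actions, of the fraction of passing points.

\begin{Th}[Bowen, Chapman, Lubotzky and Vidick \cite{bclv}; Bowen, Chapman and Vidick \cite{bcv}]\label{th:al}
There is an algorithm that maps each Turing machine to a test. The test is perfect if the machine halts, and has value less than one if it does not.
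\end{Th}

This is \cite[Theorem 7.4]{bclv}, proved in \cite{bcv}, combined with the translation of tailored games into subgroup tests in \cite{bclv}. A test in that paper draws one of finitely many challenges at random. We require a point to pass every challenge of positive probability, which preserves both conclusions. We assume $\mc P\ne\emptyset$, since otherwise the machine is known not to halt.

\medskip
The first step turns a test into a question about entropies. A \emph{dependence system} $\mc D$ consists of finite sets $\mc A_0,\mc Q_0,\mc F$, a map $\alpha_0:\mc A_0\to\mc Q_0$, and finitely many pairs of maps $f_e,f'_e:\mc A_0\to\mc F$. Its \emph{defect} is
\begin{equation}\label{eq:defect}
\inf\frac1n\Big[\Delta(\alpha_0(\vc A_0))+\sum_eH\big(f_e(\vc A_0)\,\big|\,f'_e(\vc A_0)\big)\Big],
\end{equation}
where the infimum is over all $n$ and all random $\vc A_0\in\mc A_0^n$. We call $\mc D$ \emph{solvable} if there are $n$, permutations $\pi_e$ of $[n]$, and maps $\sigma_{e,t}:\mc F\to\mc F$ with the following property. Every sequence in $\mc Q_0^n$ equals $\alpha_0(\vc a)$ for some $\vc a\in\mc A_0^n$ satisfying
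\begin{equation}\label{eq:solv}
f_e(a_t)=\sigma_{e,t}\big(f'_e(a_{\pi_e(t)})\big)\quad\text{for all }e,t.
\end{equation}

\begin{pro}\label{pro:sys}
From a test $\mc T$ and integers $r\ge\log_2|\mc W|$ and $q\ge3$ one can compute a dependence system such that the following hold.
\begin{itemize}
\item[a)] If $\mc T$ is perfect, the system is solvable for all $r,q$.
\item[b)] If $\mc T$ has value less than one, the system has positive defect for some $r,q$.
\end{itemize}
\end{pro}

The second step merges all the conditional entropies in (\ref{eq:defect}) into one mutual information. A \emph{relation} is a nonempty set $\Gamma\subseteq\mc A_1\times\mc A_2$ together with maps $\alpha_i:\mc A_i\to\mc Q_i$, all sets being finite. Its \emph{cost} is
\begin{equation}\label{eq:cost}
c(\Gamma)=\inf\frac1n\big[I(\vc A_1;\vc A_2)+\Delta(\alpha_1(\vc A_1))+\Delta(\alpha_2(\vc A_2))\big],
\end{equation}
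where the infimum is over all $n$ and all random $(\vc A_1,\vc A_2)\in\Gamma^n$.

\begin{pro}\label{pro:rel}
From a dependence system $\mc D$ and integers $k\ge1$ and $p\ge2$ one can compute a relation $\Gamma$ and a rational number $c^*$ such that the following hold.
\begin{itemize}
\item[a)] If $\mc D$ is solvable, then $c(\Gamma)\le c^*$ for all $k,p$.
\item[b)] If $\mc D$ has positive defect, then $c(\Gamma)>c^*$ for some $k,p$.
\end{itemize}
\end{pro}

The third step realizes the cost as a loss of sum capacity.

\begin{pro}\label{pro:bc}
From a relation $\Gamma$ and an integer $N_0\ge2$ one can compute a broadcast channel $T$ with rational transition probabilities such that
\[
C_1(T)\ge\log\big(N_0^2|\mc Q_1||\mc Q_2|\big)-c(\Gamma).
\]
The difference between the two sides tends to zero as $N_0\to\infty$.
\end{pro}

These propositions are proved in Appendices \ref{ap:sys}, \ref{ap:rel} and \ref{ap:bc}.

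{\it Proof of Theorem \ref{th:main}:}
Suppose that such an algorithm exists. Run it in parallel on $(W^j,jR_1,jR_2)$ for all $j$, and divide its outputs by $j$. By Property \ref{pr:basic} a), this enumerates lower bounds on $G(R_1,R_2|W)$ whose supremum is $G(R_1,R_2|W)$.

Take a finite square grid of mesh $\eta$ covering the triangle in Property \ref{pr:basic} b). Since $G$ is nondecreasing, the maximum over the grid of
\[
\lambda_1R_1+\lambda_2R_2+\eta-G(R_1,R_2|W)
\]
lies between $\Omega$ and $\Omega+\eta$. For rational $W,\lambda_1,\lambda_2$ we can therefore enumerate upper bounds on $\Omega$ whose infimum is $\Omega$. In particular, whenever $\Omega$ is less than a given computable number, we can verify this in finite time.

Given a Turing machine, compute its test by Theorem \ref{th:al}. Consider all admissible tuples $(r,q,k,p,N_0,\mu,\lambda,J,N)$ with rational $\mu$ and $\lambda$. Each tuple determines $\Gamma$, $c^*$ and $T$ through Propositions \ref{pro:sys}--\ref{pro:bc}. Put $C^*=\log(N_0^2|\mc Q_1||\mc Q_2|)-c^*$, and try to verify
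\begin{equation}\label{eq:search}
\Omega(\lambda,\mu\lambda|W_{T,J,N})<\lambda C^*+\mu\lambda\log N-\log J
\end{equation}
for all tuples in parallel.

If the machine halts, then $C_\mu(T)\ge C_1(T)\ge C^*$ for every tuple. By Theorem \ref{th:embed}, inequality (\ref{eq:search}) never holds.

If the machine does not halt, the three propositions provide $r,q,k,p,N_0$ with $C_1(T)<C^*$. As $C_\mu(T)\to C_1(T)$ when $\mu\to1$, some rational $\mu>1$ has $C_\mu(T)<C^*$. By Theorem \ref{th:embed}, inequality (\ref{eq:search}) then holds for some $\lambda,J,N$.

The search thus succeeds exactly for the machines that do not halt. This is impossible, because those machines do not form a recursively enumerable set. \eop

\section{Concluding Remarks}

Outside the capacity region of a DBC the exponent $G$ is always positive, but its value cannot be computed in general. A single-letter capacity region and an exponential strong converse therefore do not imply a single-letter exponent.

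Our channels have very large alphabets, which depend on the Turing machine. The results do not exclude exact formulas for particular channels, or for rates in a channel-dependent neighborhood of the capacity region. They also do not exclude approximation of $G$ to within a constant factor.

\appendix

\subsection{Proof of Property \ref{pr:basic}}\label{ap:basic}

Concatenating codes shows that $nG^{(n)}$ is subadditive. Hence the limit defining $G$ exists and equals the infimum. The other claims in a) and the identity in b) follow from this and the definitions.

Each output pair $(\vc y,\vc z)$ is decoded to only one message pair, so ${\rm P}_{\rm c}\le(|\mc Y||\mc Z|)^n/(|\mc K||\mc L|)$. Thus $G\ge R_1+R_2-\log(|\mc Y||\mc Z|)$. The expression under the supremum in b) is therefore negative outside the stated triangle, while it is zero at the origin. \eop

\subsection{Proof of Lemma \ref{lm:hide}}\label{ap:hide}

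First let $n=1$ and let $E$ be constant. Let $Q$ be the law of $\Lambda$, and let $P_0$ be uniform on $\mc Z^J$. Let $P$ be the law of the list when $V$ is replaced by an independent uniform vector. Data processing gives $D(Q\|P)\le\Delta(V|U,Z)$. By the variational formula for divergence,
\[
\Delta(\Lambda)=D(Q\|P)+\Ex_Q\log\frac P{P_0}\le2D(Q\|P)+\log\Ex_P\frac P{P_0}.
\]
We have
\[
\frac{P(a)}{P_0(a)}=\sum_{u=1}^J|\mc Z|\Pr\{U=u,Z=a_u\}.
\]
Under $P_0$ the summands are independent, their sum has mean one, and the $u$th has variance at most $|\mc Z|\Pr\{U=u\}^2$. With $\theta=\max_u\Pr\{U=u\}$ it follows that
\[
\Ex_P(P/P_0)=\Ex_{P_0}(P/P_0)^2\le1+|\mc Z|\theta.
\]
Also $H(U)\le\log2+(1-\theta)\log J$, so $\theta\le(\Delta(U)+\log2)/\log J$. We obtain
\[
\Delta(\Lambda)\le2\Delta(V|U,Z)+|\mc Z|\frac{\Delta(U)+\log2}{\log J}.
\]

In general, apply this bound at time $t$ conditionally on $(E,\Lambda_1,\dots,\Lambda_{t-1})$ and sum over $t$. Conditioning increases deficiency. The terms in $V_t$ therefore sum to at most $\Delta(\vc V|E,\vc U,\vc Z)$, and the terms in $U_t$ to at most $\Delta(\vc U|E,\vc\Lambda)$. \eop

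\subsection{Proof of Proposition \ref{pro:sys}}\label{ap:sys}

\emph{Construction.}
A letter of $\mc A_0$ consists of data symbols $D\in[q]$ and $D^g\in[q]$ for $g\in\Sigma$, and of names $N^w\in\{\pm1\}^{2r}$ for $w\in\mc W$, subject to
\begin{equation}\label{eq:pattern}
\{w\in\mc W:N^w=N^1\}\in\mc P.
\end{equation}
Write $N^1=(B,B')$ with $B,B'\in\{\pm1\}^r$, and let $N^w(j)$ be the $j$th entry of $N^w$. Put $\alpha_0=(D,B)$ and $\mc Q_0=[q]\times\{\pm1\}^r$. The pairs $(f_e,f'_e)$ are the following, and $\mc F$ is the union of their ranges.
\begin{itemize}
\item[(i)] $(D^g,D)$ for $g\in\Sigma$.
\item[(ii)] $(B,B')$.
\item[(iii)] $\big(D\cdot1\{N^w(j)=s\},\ D^g\cdot1\{N^{gw}(j)=s\}\big)$ for $g\in\Sigma$, $j\in[2r]$, $s=\pm1$, and all $w$ with $w,gw\in\mc W$.
\end{itemize}

\emph{Part a).}
Take an action on $[n]$ in which every point passes. Join $t$ to $tw$ whenever $w\in\mc W$ and $tw\ne t$. This graph has degree less than $|\mc W|\le2^r$, so it has a proper coloring $\chi_t\in\{\pm1\}^r$. Given any $(\vc D,\vc B)$, let $B'_t$ be the entrywise product of $B_t$ and $\chi_t$, and put $D^g_t=D_{tg}$ and $N^w_t=N^1_{tw}$.

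The name $N^1_t$ determines $\chi_t$. Hence $N^w_t=N^1_t$ exactly when $tw=t$, and (\ref{eq:pattern}) holds. Condition (\ref{eq:solv}) holds with $\pi_e(t)=tg$ in (i), $\pi_e(t)=t$ in (ii), and $\pi_e(t)=tg^{-1}$ in (iii). The map $\sigma_{e,t}$ is multiplication by $\chi_t$ in (ii) and the identity otherwise.

\emph{Part b).}
Suppose that the defect is zero for all $r,q$. We show that $\mc T$ has value one. Fix $r$, put $\delta=1/\log q<1$, and choose $\vc A_0$ for which the bracket in (\ref{eq:defect}) is at most $\delta n$. Below, $O(\cdot)$ and $o(1)$ refer to $q\to\infty$ with $\mc T$ and $r$ fixed, and are uniform in $n$.

Call $(\vc S,\vc S')=(\vc N^w(j),\vc N^{gw}(j))$ a \emph{$g$-pair}. Let $\vc D^*=(\vc D,(\vc D^g)_{g\in\Sigma})$.

\emph{Step 1: $g$-pairs preserve distances.}
Take two $g$-pairs with the same $g$, possibly the same pair twice. Consider any joint law under which $(\vc D^*,\vc S,\vc S')$ and $(\vc D^*,\tilde{\vc S},\tilde{\vc S}')$ each have their original law. We claim that
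\begin{equation}\label{eq:iso}
\Ex\big|\dH(\vc S,\tilde{\vc S})-\dH(\vc S',\tilde{\vc S}')\big|\le24\delta.
\end{equation}
Let $\Xi=(\vc S,\vc S',\tilde{\vc S},\tilde{\vc S}')$. For signs $s,\tilde s$ put $\mc I=\{t:S_t=s\text{ or }\tilde S_t=\tilde s\}$, and define $\mc I'$ in the same way from the primed vectors. Let $(\vc f,\vc f')$ and $(\tilde{\vc f},\tilde{\vc f}')$ be the corresponding sequences from (iii).

Given $\Xi=\xi$, the restriction of $\vc D$ to $\mc I$ is a function of $(\vc f,\tilde{\vc f})$. Moreover $(\vc f',\tilde{\vc f}')$ is a function of the restriction of $\vc D^g$ to $\mc I'$. Hence
\[
|\mc I|\log q-\Delta(\vc D|\Xi=\xi)\le|\mc I'|\log q+H(\vc f|\vc f',\Xi=\xi)+H(\tilde{\vc f}|\tilde{\vc f}',\Xi=\xi).
\]
Since $H(\Xi)\le4n\log2$, averaging gives
\[
\Ex(|\mc I|-|\mc I'|)^+\le\frac{(3\delta+4\log2)n}{\log q}\le6\delta n.
\]
As $(s,\tilde s)$ varies, the four complements of $\mc I$ partition $[n]$, and so do those of $\mc I'$. Each unnormalized distance in (\ref{eq:iso}) is the total size of the two cells with $s\ne\tilde s$. Their difference is therefore at most $\sum_{s,\tilde s}(|\mc I|-|\mc I'|)^+$ in absolute value. This proves (\ref{eq:iso}).

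\emph{Step 2: fixing the data.}
By (i) and (ii),
\[
\Delta(\vc B|\vc D^*)\le\Delta(\vc D,\vc B)+\sum_gH(\vc D^g|\vc D)\le\delta n,\qquad
\Delta(\vc B'|\vc D^*)\le\Delta(\vc B|\vc D^*)+H(\vc B|\vc B')\le2\delta n.
\]
In (\ref{eq:iso}) we may choose the worst coupling separately for each value of $\vc D^*$, and there are only $O(1)$ pairs. So there is a value of $\vc D^*$ given which the following hold.
\begin{itemize}
\item[(P1)] $\Delta(\vc B)+\Delta(\vc B')=O(\delta n)$.
\item[(P2)] For every $g$ and \emph{every} coupling of two $g$-pairs, the left side of (\ref{eq:iso}) is $O(\delta)$.
\end{itemize}
From now on we condition on this value. Call a random vector in $\{\pm1\}^n$ \emph{nearly uniform} if it can be coupled with a uniform vector at expected distance $o(1)$. By (P1) and (F2), each $\vc N^1(j)$ is nearly uniform.

\emph{Step 3: a signed permutation for each generator.}
Fix $g$ and the $g$-pair $(\vc S,\vc S')=(\vc N^1(1),\vc N^g(1))$. Couple it with a uniform $\vc X\in\{\pm1\}^n$ so that $\Ex\,\dH(\vc X,\vc S)=o(1)$. Given any coupling $(\vc X,\tilde{\vc X})$ of two uniform vectors, generate $(\vc S,\vc S')$ from $\vc X$ and $(\tilde{\vc S},\tilde{\vc S}')$ from $\tilde{\vc X}$, independently and by the same conditional law. By (P2),
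\begin{equation}\label{eq:iso2}
\Ex\,\dH(\vc S',\tilde{\vc S}')=\Ex\,\dH(\vc X,\tilde{\vc X})+o(1).
\end{equation}

Put $F_t(\vc x)=\Ex[S'_t|\vc X=\vc x]$. Let $a_k(t)$ be the sum of the squared Fourier coefficients of $F_t$ of degree $k$, and let $a_k$ be its average over $t$. Choose the pairs $(X_i,\tilde X_i)$ independently, each with correlation $\rho$. Then (\ref{eq:iso2}) reads $\sum_k\rho^ka_k=\rho+o(1)$. The case $\rho=0$ gives $a_0=o(1)$. The case $\rho=\frac12$ then gives $\frac12a_1+\frac14(1-a_1)\ge\frac12-o(1)$. Thus $a_1=1-o(1)$.

We use the theorem of Friedgut, Kalai and Naor \cite{fkn}, in the form given in \cite[Section 2.5]{od}. It states that a function $\{\pm1\}^n\to\{\pm1\}$ with degree-one weight at least $1-u$ differs from some $\pm x_i$ on a fraction $O(u)$ of the points, with an absolute constant.

Let $u_t=1-a_1(t)$. Since $|F_t|\le1$, both ${\rm sgn}\,F_t$ and the degree-one part of $F_t$ are within $\sqrt{u_t}$ of $F_t$ in $L^2$, where we put ${\rm sgn}\,0=1$. Hence ${\rm sgn}\,F_t$ has degree-one weight at least $1-4u_t$. So there are an index $i(t)$ and a sign $s(t)$ with $\|F_t-s(t)x_{i(t)}\|_2=O(\sqrt{u_t})$. Averaging over $t$, we get
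\begin{equation}\label{eq:dict}
\frac1n\sum_t\Pr\{S'_t\ne s(t)X_{i(t)}\}=o(1).
\end{equation}

Now let $\tilde{\vc X}$ be $\vc X$ with every coordinate outside the image of $i(\cdot)$ negated. By (\ref{eq:dict}), the left side of (\ref{eq:iso2}) is $o(1)$. The image therefore misses only $o(1)n$ indices, and we can change $o(1)n$ values of $i(\cdot)$ to make it a permutation. Define the isometry $\Pi_g$ by $(\Pi_g\vc x)_t=s(t)x_{i(t)}$. Then
\begin{equation}\label{eq:Pi}
\Ex\,\dH(\vc S',\Pi_g\vc S)=o(1).
\end{equation}
In particular, $\vc S'$ is nearly uniform.

\emph{Step 4: passing to words.}
Let $(\tilde{\vc S},\tilde{\vc S}')$ be any $g$-pair with one nearly uniform component. Couple it with $(\vc S,\vc S')$ so that this component is at expected distance $o(1)$ from its counterpart. By (P2), the other two components are also at expected distance $o(1)$. Hence (\ref{eq:Pi}) holds for $(\tilde{\vc S},\tilde{\vc S}')$, and both of its components are nearly uniform.

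Extend $g\mapsto\Pi_g$ to a homomorphism of the free group. Induction on the length of $w$ now gives
\begin{equation}\label{eq:words}
\Ex\,\dH\big(\vc N^w(j),\Pi_w\vc N^1(j)\big)=o(1)\quad\text{for all }w\in\mc W,\ j\in[2r].
\end{equation}
For a word beginning with $g$, the induction hypothesis makes the first component of the relevant $g$-pair nearly uniform. For a word beginning with $g^{-1}$, it does so for the second.

\emph{Step 5: a finite action.}
Let $g$ act on $[n]\times\{\pm1\}$ by $(t,\tau)g=(i(t),\tau s(t))$, with the $i(\cdot)$ and $s(\cdot)$ found for $g$. Regard $\vc x\in\{\pm1\}^n$ as the function $\vc x(t,\tau)=\tau x_t$. Then $(\Pi_w\vc x)(v)=\vc x(vw)$ for all points $v$ and words $w$.

Take $t$ uniform and independent of everything else, and put $v=(t,1)$. By (\ref{eq:words}), with probability $1-o(1)$ we have $N^w_t=\vc N^1(vw)$ for all $w\in\mc W$. By (P1) and (F2), for each $w$,
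\[
\Pr\{vw\ne v\text{ and }\vc B(vw)=\vc B(v)\}\le2^{-r}+o(1).
\]
Outside these exceptional events, $\{w\in\mc W:vw=v\}=\{w\in\mc W:N^w_t=N^1_t\}$, and this set belongs to $\mc P$ by (\ref{eq:pattern}). The points $(t,1)$ and $(t,-1)$ have the same stabilizer. The value of $\mc T$ is thus at least $1-|\mc W|2^{-r}-o(1)$. Letting $q\to\infty$ and then $r\to\infty$ completes the proof. \eop

\subsection{Proof of Proposition \ref{pro:rel}}\label{ap:rel}

Put $\varepsilon=1/p$. We first show that ruling out one value at an unpredictable address of a random table requires about $\varepsilon$ nats of information, and that doing so at two addresses requires twice as much. The argument is a variant of the usual entropy proof of the lower bound for the index function in one-way communication.

\begin{lm}\label{lm:table}
Let $F_1,\dots,F_n$ be random maps from a finite set $\mc J$ to $[p]$, and let $Y,E$ be random variables. Let $(J_t,Z_t)$ and $(\tilde J_t,\tilde Z_t)$ be functions of $(Y,E)$ with values in $\mc J\times[p]$, such that $F_t(J_t)\ne Z_t$ and $F_t(\tilde J_t)\ne\tilde Z_t$ almost surely. Suppose that, for some map $\gamma:\mc J\to[s]$ with $s\ge2$,
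\[
\Delta(\vc F|E)\le an,\qquad\Delta(\gamma(\vc J)|\vc F,E)\le bn,\qquad\Delta(\gamma(\tilde{\vc J})|\vc F,E)\le bn.
\]
Then
\[
\frac1nI(\vc F;Y|E)\ge\varepsilon\big(1+\Ex\,\dH(\vc J,\tilde{\vc J})\big)-\varepsilon^2-16\varepsilon\,\frac{b+s^{-1/4}}{\log s}-s^{-1/4}\sqrt a.
\]
\end{lm}

{\it Proof:} Fix $t$ and condition on a value of $(F_1,\dots,F_{t-1},E)$. Let $\phi$ be the probability that $F_t(J_t)=Z_t$ or $F_t(\tilde J_t)=\tilde Z_t$ when $F_t$ and $Y$ are drawn independently from their marginals. This event has probability zero under the joint law, so
\[
I(F_t;Y)\ge-\log(1-\phi)\ge\phi.
\]

Call a value of $J_t$ heavy if its probability exceeds $s^{-1/2}$. The image of the heavy values under $\gamma$ has uniform measure at most $s^{-1/2}$. The variational formula for divergence gives
\[
\tfrac14\log s\cdot\Pr\{J_t\text{ is heavy}\}\le\Delta(\gamma(J_t))+\log(1+s^{-1/4}).
\]
The same holds for $\tilde J_t$.

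Let $\mc I=\{J_t,\tilde J_t\}$ if neither address is heavy, and let $\mc I=\emptyset$ otherwise. Each address lies in $\mc I$ with probability at most $2s^{-1/2}$. Order the addresses. The restriction of $F_t$ to a fixed set of addresses has deficiency at most the sum, over $j$ in that set, of $\Delta(F_t(j)|F_t(j'),j'<j)$. Averaged over the law of $\mc I$, this is at most $2s^{-1/2}\Delta(F_t)$. By Pinsker's inequality, the restriction is on average within $s^{-1/4}\sqrt{\Delta(F_t)}$ of uniform in total variation.

For a uniform table, the event defining $\phi$ has probability at least $\varepsilon|\{J_t,\tilde J_t\}|-\varepsilon^2$ given $Y$. Therefore
\[
\phi\ge\varepsilon\big(1+\Pr\{J_t\ne\tilde J_t\}\big)-\varepsilon^2-2\varepsilon\Pr\{\mc I=\emptyset\}-s^{-1/4}\sqrt{\Delta(F_t)}.
\]
Average over the conditioning and over $t$. The chain rule and the concavity of the square root give the lemma. \eop

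\emph{Construction.}
Repeat each pair of $\mc D$ exactly $k$ times, and number the resulting pairs $e=1,\dots,m$. Set $\rho=p^{2m+8}$ and $c^*=m(\varepsilon+\varepsilon^2)$.
\begin{itemize}
\item A letter of $\mc A_1$ consists of $A_0\in\mc A_0$ and, for each $e$, keys $U_e,U'_e\in[\rho]$ and tables $\Phi_e,\Phi'_e:[2^{p^e}]\to[p]$.
\item A letter of $\mc A_2$ consists, for each $e$, of keys $V_e,V'_e\in[2^{p^e}]$ and tables $\Psi_e,\Psi'_e:[\rho]\times\mc F\to[p]$.
\end{itemize}
A pair of letters belongs to $\Gamma$ if, for every $e$,
\begin{equation}\label{eq:Gamma}
\Phi_e(V_e)\ne\Psi_e\big(U_e,f_e(A_0)\big)\quad\text{and}\quad
\Phi'_e(V'_e)\ne\Psi'_e\big(U'_e,f'_e(A_0)\big).
\end{equation}
Put $\alpha_1=(\alpha_0(A_0),(U_e,\Phi'_e)_e)$ and $\alpha_2=(V'_e,\Psi_e)_e$. The sets $\mc Q_1,\mc Q_2$ are the corresponding full products.

\emph{Part a).}
Draw the sequences $\alpha_1(\vc A_1)$ and $\alpha_2(\vc A_2)$ uniformly and independently. Choose $\vc A_0$ as a function of the $\mc Q_0$-components so that (\ref{eq:solv}) holds. With $t'=\pi_e(t)$, define the remaining components by
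\[
\Phi_{e,t}=\Phi'_{e,t'},\qquad U'_{e,t'}=U_{e,t},\qquad V_{e,t}=V'_{e,t'},\qquad
\Psi'_{e,t'}(u,y)=\Psi_{e,t}(u,\sigma_{e,t}(y)).
\]
Each $\vc A_i$ is now a function of $\alpha_i(\vc A_i)$. The second condition in (\ref{eq:Gamma}) at time $t'$ coincides with the first at time $t$. As the tables $\Psi_{e,t}$ are independent and uniform, the event $(\vc A_1,\vc A_2)\in\Gamma^n$ has probability $(1-\varepsilon)^{mn}$. Conditionally on this event, the bracket in (\ref{eq:cost}) equals
\[
\Delta\big(\alpha_1(\vc A_1),\alpha_2(\vc A_2)\big)=-mn\log(1-\varepsilon)\le nc^*.
\]

\emph{Part b).}
Suppose that $c(\Gamma)\le c^*$. Constants in $O(\cdot)$ depend only on $\mc D$ and $k$. Choose $(\vc A_1,\vc A_2)$ for which the bracket in (\ref{eq:cost}) is at most $n(c^*+\varepsilon^2)$. Then
\begin{equation}\label{eq:budget}
I(\vc A_1;\vc A_2)\le n\big(m\varepsilon+O(\varepsilon^2)\big),\qquad
\Delta(\alpha_1(\vc A_1)|\vc A_2)+\Delta(\alpha_2(\vc A_2)|\vc A_1)=O(\varepsilon n).
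\end{equation}
Write $\vc f_i=f_i(\vc A_0)$ and $\vc f'_i=f'_i(\vc A_0)$. Fix $e$ and put
\[
E_0=(\vc\Psi_i,\vc V_i)_{i<e},\qquad S=(\vc\Phi_e,\vc U_e,\vc f_e),\qquad S'=(\vc\Phi'_e,\vc U'_e,\vc f'_e).
\]
Here $E_0$ is a function of $\vc A_2$, and $S,S'$ are functions of $\vc A_1$. Hence
\begin{equation}\label{eq:split}
I(\vc A_1;\vc A_2)=I(\vc A_1;E_0)+I(S,S';\vc A_2|E_0)+I(\vc A_1;\vc A_2|E_0,S,S').
\end{equation}
We show that each index $i\ne e$ uses about $\varepsilon n$ of the budget in (\ref{eq:budget}). The index $e$ uses more than that unless $S'$ nearly determines $(\vc U_e,\vc f_e)$.

\emph{Step 1: the indices $i<e$.}
Apply Lemma \ref{lm:table} to the first condition in (\ref{eq:Gamma}), with
\[
\vc F=\vc\Psi_i,\qquad Y=\vc A_1,\qquad E=\big((\vc\Psi_j)_{j<i},(\vc V_j)_{j\le i}\big),\qquad\vc J=\tilde{\vc J}=(\vc U_i,\vc f_i),
\]
and with $\gamma$ the projection on the key. By (\ref{eq:budget}) and the sizes of the keys $V_j$, we may take
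\begin{equation}\label{eq:par1}
s=p^{2m+8},\qquad a=O(p^m),\qquad b=O(\varepsilon).
\end{equation}
All error terms in the lemma are then $O(\varepsilon^2)$. The chain rule gives
\[
I(\vc A_1;E_0)\ge n\big[(e-1)\varepsilon-O(\varepsilon^2)\big].
\]

\emph{Step 2: the indices $i>e$.}
Apply the lemma to the second condition in (\ref{eq:Gamma}), with
\[
\vc F=\vc\Phi'_i,\qquad Y=\vc A_2,\qquad E=\big(E_0,S,\vc A_0,(\vc U'_j)_{j\ge e},(\vc\Phi'_j)_{e\le j<i}\big),\qquad\vc J=\tilde{\vc J}=\vc V'_i,
\]
and with $\gamma$ the identity. The components of $E$ other than $E_0$ have total entropy $O(2^{p^{i-1}}n\log p)$. Also $(\vc F,E)$ is a function of $\vc A_1$, $(\vc\Psi_j)_{j<e}$ and $(\vc V_j)_{j<e}$, and the last of these has entropy $O(p^{i-1}n)$. By (\ref{eq:budget}), we may take
\begin{equation}\label{eq:par2}
s=2^{p^i},\qquad a=O(2^{p^{i-1}}\log p),\qquad b=O(p^{i-1}).
\end{equation}
Again all error terms are $O(\varepsilon^2)$. The chain rule gives
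\[
I(\vc A_1;\vc A_2|E_0,S,S')\ge n\big[(m-e)\varepsilon-O(\varepsilon^2)\big].
\]
Combining Steps 1 and 2 with (\ref{eq:budget}) and (\ref{eq:split}), we obtain
\begin{equation}\label{eq:left}
I(S,S';\vc A_2|E_0)\le n\big[\varepsilon+O(\varepsilon^2)\big].
\end{equation}

\emph{Step 3: the index $e$.}
Repeat Step 2 with $i=e$ and $E=(E_0,\vc U'_e,\vc f'_e)$. The parameters (\ref{eq:par2}) remain valid, and we get
\begin{equation}\label{eq:source}
I(S';\vc A_2|E_0)\ge n\big[\varepsilon-O(\varepsilon^2)\big].
\end{equation}
Let $\tilde S=(\tilde{\vc\Phi}_e,\tilde{\vc U}_e,\tilde{\vc f}_e)$ be a conditionally independent copy of $S$ given $(S',\vc A_2)$. The pairs $(S,\vc A_2)$ and $(\tilde S,\vc A_2)$ have the same law, so both satisfy the first condition in (\ref{eq:Gamma}). Put
\[
\vc J=(\vc U_e,\vc f_e),\qquad\tilde{\vc J}=(\tilde{\vc U}_e,\tilde{\vc f}_e),\qquad d=\Ex\,\dH(\vc J,\tilde{\vc J}).
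\]
Apply the lemma with $\vc F=\vc\Psi_e$, $Y=(S,\tilde S)$, $E=(E_0,\vc V_e)$ and the parameters (\ref{eq:par1}). This gives the first inequality in
\begin{align*}
n\big[\varepsilon(1+d)-O(\varepsilon^2)\big]
&\le I(S,\tilde S,S';\vc A_2|E_0)\\
&\le I(S';\vc A_2|E_0)+2I(S;\vc A_2|S',E_0)\\
&=2I(S,S';\vc A_2|E_0)-I(S';\vc A_2|E_0)\\
&\le n\big[\varepsilon+O(\varepsilon^2)\big].
\end{align*}
The second inequality uses the conditional independence of $S$ and $\tilde S$. The last uses (\ref{eq:left}) and (\ref{eq:source}).

It follows that $d=O(\varepsilon)$. Conditional independence also gives $H(\vc J|S',\vc A_2)\le H(\vc J|\tilde{\vc J})$. By (F3) and (\ref{eq:budget}),
\begin{equation}\label{eq:det}
H(\vc U_e,\vc f_e|\vc\Phi'_e,\vc U'_e,\vc f'_e)\le H(\vc J|\tilde{\vc J})+I(\vc A_1;\vc A_2)=O(\varepsilon n\log p).
\end{equation}

\emph{Step 4: removing the keys.}
Inequality (\ref{eq:det}) holds for every $e$. Let $E_e=((\vc\Phi'_i)_{i\le m},(\vc U_i)_{i<e})$ for $1\le e\le m+1$. From (\ref{eq:det}) and (\ref{eq:budget}), respectively,
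\begin{align*}
H(\vc U_e,\vc f_e|\vc f'_e,E_e)&\le n\log\rho+O(\varepsilon n\log p),\\
H(\vc U_e|\vc f'_e,E_e)&\ge n\log\rho-I(\vc U_e;\vc A_0|E_e)-O(\varepsilon n).
\end{align*}
Subtracting, and conditioning further, gives
\[
H(\vc f_e|\vc f'_e,E_{m+1})\le I(\vc U_e;\vc A_0|E_e)+O(\varepsilon n\log p).
\]
The mutual informations on the right sum over $e$ to at most $n\log|\mc A_0|$, and each pair of $\mc D$ occurs $k$ times on the left. Moreover $\Delta(\alpha_0(\vc A_0)|E_{m+1})=O(\varepsilon n)$ by (\ref{eq:budget}). Conditioning on the best value of $E_{m+1}$ shows that the defect of $\mc D$ is at most
\[
\frac{\log|\mc A_0|}{k}+O\Big(\frac{\log p}{p}\Big).
\]
If the defect is positive, this is false when first $k$ and then $p$ are chosen large. For such $k$ and $p$ we have $c(\Gamma)>c^*$. \eop

\subsection{Proof of Proposition \ref{pro:bc}}\label{ap:bc}

The input of $T$ is $(A_1,A_2,M_1,M_2)\in\Gamma\times[N_0]^2$. Receiver $i$ observes $Y_i=(\alpha_i(A_i),\Lambda_i)$. Here $\Lambda_i\in[N_0]^{\mc A_i}$ is an array whose entry at $A_i$ is $M_i$ and whose other entries are independent uniform noise.

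For the lower bound, take any random $(\vc A_1,\vc A_2)\in\Gamma^n$ and independent uniform $\vc M_1,\vc M_2$. Then
\[
I(\vc A_i,\vc M_i;\vc Y_i)=H(\alpha_i(\vc A_i))+n\log N_0.
\]
Fact (F1), with $\mu=1$, $K=(\vc A_1,\vc M_1)$ and $L=(\vc A_2,\vc M_2)$, gives the stated inequality.

For the converse we first consider one letter and drop the index $i$. Let $S=(A,M)$ have any law $P$. The likelihood ratio of $\Lambda$ given $S$ to its marginal is $1/\sum_aP(a,\Lambda(a))$. Given $S$, this sum has mean at most $P(S)+1/N_0$. By Jensen's inequality,
\[
I(S;\Lambda)\ge H(S)-\Ex\log\Big(1+\frac1{N_0P(S)}\Big).
\]
The values with $P(s)\ge N_0^{-1/2}$ contribute at most $N_0^{-1/2}$ to the last expectation. The other values have total probability $\theta\le2H(S)/\log N_0$. By $\log(1+x)\le\sqrt x$ and the Cauchy--Schwarz inequality, they contribute at most $\sqrt{|\mc A|\theta}$. Hence
\begin{equation}\label{eq:array}
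I(S;\Lambda)\ge(1-\eta)H(S)-\eta,\qquad\eta=N_0^{-1/2}+\sqrt{|\mc A|/\log N_0}.
\end{equation}

Let $N_0$ be large enough that $\eta<1$ for both receivers. Take a reliable code for $T$ with independent messages $K_1,K_2$. Apply (\ref{eq:array}) at each time, conditionally on $K_i$ and the earlier letters of $(\vc A_i,\vc M_i)$. This gives
\[
I(\vc A_i,\vc M_i;\vc\Lambda_i|K_i)\ge H(\vc A_i|K_i)-n\eta',
\]
where $\eta'$ does not depend on the code and tends to zero as $N_0\to\infty$. We also have
\begin{align*}
H(\vc Y_i)&\le H(\alpha_i(\vc A_i))+n|\mc A_i|\log N_0,\\
H(\vc Y_i|K_i)&\ge n(|\mc A_i|-1)\log N_0+I(\vc A_i,\vc M_i;\vc\Lambda_i|K_i).
\end{align*}
The independence of the messages implies $H(\vc A_1|K_1)+H(\vc A_2|K_2)\ge I(\vc A_1;\vc A_2)$. Therefore
\[
I(K_1;\vc Y_1)+I(K_2;\vc Y_2)\le n\big[\log(N_0^2|\mc Q_1||\mc Q_2|)-c(\Gamma)+2\eta'\big].
\]
Fano's inequality completes the proof. \eop

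\begin{thebibliography}{99}

\bibitem{cov} T. M. Cover, ``Broadcast channels,'' {\it IEEE Trans. Inform. Theory}, vol. 18, no. 1, 1972.

\bibitem{ber} P. P. Bergmans, ``Random coding theorem for broadcast channels with degraded components,'' {\it IEEE Trans. Inform. Theory}, vol. 19, pp. 197--207, 1973.

\bibitem{gal} R. G. Gallager, ``Capacity and coding for degraded broadcast channels,'' {\it Problemy Peredachi Informatsii}, vol. 10, no. 3, pp. 3--14, 1974.

\bibitem{ak} R. Ahlswede and J. K\"orner, ``Source coding with side information and a converse for degraded broadcast channels,'' {\it IEEE Trans. Inform. Theory}, vol. 21, pp. 629--637, 1975.

\bibitem{agk} R. Ahlswede, P. G\'acs, and J. K\"orner, ``Bounds on conditional probabilities with applications in multi-user communication,'' {\it Z. Wahrscheinlichkeitstheorie verw. Gebiete}, vol. 34, pp. 157--177, 1976.

\bibitem{lhv} J. Liu, R. van Handel, and S. Verd\'u, ``Second-order converses via reverse hypercontractivity,'' arXiv:1812.10129, 2018.

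\bibitem{ooh} Y. Oohama, ``Strong converse exponent for degraded broadcast channels at rates outside the capacity region,'' {\it Proc. IEEE ISIT}, 2015; arXiv:1504.05941.

\bibitem{ari} S. Arimoto, ``On the converse to the coding theorem for discrete memoryless channels,'' {\it IEEE Trans. Inform. Theory}, vol. 19, pp. 357--359, 1973.

\bibitem{dk} G. Dueck and J. K\"orner, ``Reliability function of a discrete memoryless channel at rates above capacity,'' {\it IEEE Trans. Inform. Theory}, vol. 25, pp. 82--85, 1979.

\bibitem{tw} D. Takeuchi and S. Watanabe, ``Tight exponential strong converse for source coding problem with encoded side information,'' arXiv:2209.10275, 2022.

\bibitem{wat} S. Watanabe, ``Tight exponential strong converses for lossy source coding with side-information and distributed function computation,'' arXiv:2504.16380, 2025.

\bibitem{mar79} K. Marton, ``A coding theorem for the discrete memoryless broadcast channel,'' {\it IEEE Trans. Inform. Theory}, vol. 25, pp. 306--311, 1979.

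\bibitem{hll} M. Huang, Y. Liu, and Y. Liu, ``Sub-optimality of Marton's inner bound for the two-receiver broadcast channel,'' arXiv:2608.19869, 2026.

\bibitem{ge} W. Gu and M. Effros, ``A strong converse for a collection of network source coding problems,'' {\it Proc. IEEE ISIT}, 2009.

\bibitem{tyw} H. Tyagi and S. Watanabe, ``Strong converse using change of measure arguments,'' arXiv:1805.04625, 2018.

\bibitem{bclv} L. Bowen, M. Chapman, A. Lubotzky, and T. Vidick, ``The Aldous--Lyons conjecture I: Subgroup tests,'' arXiv:2408.00110.

\bibitem{bcv} L. Bowen, M. Chapman, and T. Vidick, ``The Aldous--Lyons conjecture II: Undecidability,'' arXiv:2501.00173.

\bibitem{mip} Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen, ``MIP$^*$=RE,'' arXiv:2001.04383, 2020.

\bibitem{fv} U. Feige and O. Verbitsky, ``Error reduction by parallel repetition---a negative result,'' {\it Combinatorica}, vol. 22, pp. 461--478, 2002.

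\bibitem{ep} D. Elkouss and D. P\'erez-Garc\'ia, ``Memory effects can make the transmission capability of a communication channel uncomputable,'' {\it Nature Communications}, vol. 9, art. 1149, 2018.

\bibitem{li} C. T. Li, ``Undecidability of network coding, conditional information inequalities, and conditional independence implication,'' {\it IEEE Trans. Inform. Theory}, vol. 69, no. 6, 2023.

\bibitem{mar86} K. Marton, ``A simple proof of the blowing-up lemma,'' {\it IEEE Trans. Inform. Theory}, vol. 32, pp. 445--446, 1986.

\bibitem{fkn} E. Friedgut, G. Kalai, and A. Naor, ``Boolean functions whose Fourier transform is concentrated on the first two levels,'' {\it Adv. Appl. Math.}, vol. 29, pp. 427--437, 2002.

\bibitem{od} R. O'Donnell, {\it Analysis of Boolean Functions}. Cambridge University Press, 2014.

\end{thebibliography}
\end{document}
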